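\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Cay}{\operatorname{Cay}}
\title[A short proof of singularity for hyperbolic lattices]{A short proof of the singularity of harmonic measures for hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bogachev proved that finitely supported admissible random walks on a cocompact lattice in $\Isom(\HH^n)$ have singular hitting measures, provided that the lattice has a convex cocompact codimension-one subgroup. We give a short elementary proof. Solving $N$ linear equations in $N+1$ unknowns produces a nonzero boundary function whose harmonic extension vanishes on a half-space. Magnification at a Lebesgue density point shows that this is possible only when the hitting measure is singular. The proof needs no Green function, Martin boundary, geodesic current or von Neumann dimension. By a separate averaging argument we then remove the hypothesis on subgroups, and obtain the singularity conjecture of Kaimanovich and Le Prince for all real hyperbolic lattices.
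\end{abstract}

\maketitle

\section{Introduction}

Consider a lattice $\Gamma<\Isom(\HH^n)$, $n\geq2$, a point $o\in\HH^n$, and a probability measure $\mu$ on $\Gamma$ with finite support. We assume that $\mu$ is {\em admissible}: each element of $\Gamma$ is a product of elements of $\supp\mu$. If $s_1,s_2,\ldots$ are independent with law $\mu$, then almost surely $s_1\cdots s_ko$ tends to a point of $\partial\HH^n$; see Kaimanovich \cite{Kai00}. The law $\nu$ of this point, which is independent of $o$, is the {\em hitting} or {\em harmonic measure}. We write $\lambda$ for the normalized Lebesgue measure on $\partial\HH^n$ seen from $o$.

Furstenberg \cite{Fur71} showed that $\nu$ can be absolutely continuous if infinite supports are allowed. According to the singularity conjecture of Kaimanovich--Le Prince \cite{KLP11}, finite support should force $\nu\perp\lambda$. Our main purpose is to give a short proof of the following result of Bogachev \cite[Theorem~1.1]{Bog26}. As in Sageev \cite{Sageev95}, a subgroup $H<\Gamma$ has {\em codimension one} if $H\backslash\Cay(\Gamma,S)$ has at least two ends for one, and hence every, finite generating set $S$.

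\begin{theorem}[Bogachev]\label{thm:main}
If a cocompact lattice $\Gamma<\Isom(\HH^n)$, $n\geq2$, has a convex cocompact subgroup $H$ of codimension one, then $\nu\perp\lambda$ for every finitely supported admissible probability measure $\mu$ on $\Gamma$.
\end{theorem}

Torsion in $\Gamma$ is allowed, and no symmetry of $\mu$ is assumed.

The nonuniform case of the conjecture is due to Guivarc'h--Le Jan \cite{GLJ93} for $n=2$, and to Gekhtman--Tiozzo \cite{GT} and Randecker--Tiozzo \cite{RT21} in general. Cocompact Fuchsian groups were treated independently by B\'enard \cite{Benard26}, through winding statistics on finite covers, and by Kosenko--Tiozzo \cite{KT}, through geodesic currents and Fourier analysis. Bogachev obtained Theorem~\ref{thm:main} by developing the second approach. He deduced the conjecture for cocompact Kleinian groups, using the surface subgroups of Kahn--Markovic \cite{KM}, and for cocompact lattices that are cubulated or whose quotients contain a closed totally geodesic hypersurface. For discrete groups of infinite covolume, see Kim--Zimmer \cite{KZ}.

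In our proof the subgroup serves only to make a certain linear system finite. One more lemma allows us to do without it.

\begin{theorem}\label{thm:all}
If $\Gamma<\Isom(\HH^n)$, $n\geq2$, is any lattice, then $\nu\perp\lambda$ for every finitely supported admissible probability measure $\mu$ on $\Gamma$.
\end{theorem}

To our knowledge this is new for $n\geq4$, where the problem is left open in \cite{Bog26}; see also Sakamoto \cite[Section~1.1]{Sak26}. For $n=3$ it makes the result independent of the Kahn--Markovic theorem. The additional lemma plays no part in the proof of Theorem~\ref{thm:main}.

\subsection*{Line of argument and organization}
We keep two ideas of Kosenko--Tiozzo \cite{KT} and Bogachev \cite{Bog26}. The first is a barrier $A\subset\Gamma$, made of finitely many cosets $Hb_1,\ldots,Hb_N$, which the walk cannot jump over. The second is to find a boundary function $f$ annihilated by all the measures $a_*\nu$, $a\in A$, and to play it against the injectivity of the integral transform with kernel $|z-w|^{-2(n-1)}$. We find $f$, and reach the transform, by different means.

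In \cite{Bog26} the function $f$ is square-integrable for an $H$-invariant measure and comes from a comparison of von Neumann dimensions. We take $f$ bounded and {\em $H$-invariant}. There are then just $N$ conditions to satisfy, and a step function with $N+1$ steps will do.

In \cite{Bog26} the transform enters by factoring the Na\"im kernel through $\ell^2(A)$ and identifying the Na\"im and Liouville currents. This rests on the inverse of a compressed Green operator, Ancona inequalities, the Martin boundary, absolute continuity for the reflected walk, and ergodicity of the geodesic flow. We replace all of these by the Lebesgue differentiation theorem. Near a density point, any nonsingular measure is close to a multiple of $\lambda$, and magnifying it by elements of $\Gamma$ produces the kernel $|z-w|^{-2(n-1)}$ directly. Magnification at a conical point is a classical device of rigidity theory; see Sullivan \cite{Sul81} and Tukia \cite{Tuk85}. About the walk we need only its convergence and the Markov property.

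Section~\ref{sec:harmonic} constructs $f$, and Section~\ref{sec:density} shows that its existence forces singularity. Section~\ref{sec:proofs} concludes the proof of Theorem~\ref{thm:main} and then turns to Theorem~\ref{thm:all}.

\section{Harmonic functions and convex cocompact subgroups}\label{sec:harmonic}

Choose $o$ with trivial stabilizer in $\Gamma$ and use the Poincar\'e ball centered at $o$. Thus $\partial\HH^n$ is the unit sphere of $\RR^n$, of dimension $d=n-1$. We write $\dist$ for hyperbolic distance and $|\cdot|$ for the Euclidean norm. Recall that a discrete group $H$ acts properly discontinuously on the complement of its limit set $\Lambda_H$, that the limit set of a lattice is the whole sphere, and that all orbits of a lattice on the sphere are dense; see Ratcliffe \cite[Chapter~12]{Rat}.

A {\em half-space} $U$ is a component of the complement of a hyperplane in $\HH^n$. It determines an open round cap $U^\infty\subset\partial\HH^n$, and a sequence in $\HH^n$ converging to a point of $U^\infty$ eventually lies in $U$.

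The walk $Z_k=xs_1\cdots s_k$ started at $x\in\Gamma$ has a limit $Z_\infty=\lim Z_ko$ with law $x_*\nu$. The {\em harmonic extension} of a bounded Borel function $f:\partial\HH^n\to\RR$ is
$$
u_f(x)=\EE_xf(Z_\infty)=\int f\,d(x_*\nu).
$$
If $\tau\geq0$ is the time of the first visit to a set $A\subset\Gamma$, the Markov property gives
\begin{equation}\label{eq:stop}
u_f(x)=\EE_x\bigl[u_f(Z_\tau);\,\tau<\infty\bigr]+\EE_x\bigl[f(Z_\infty);\,\tau=\infty\bigr].
\end{equation}
We call $f$ {\em invisible from} a half-space $U$ if
$$
f=0\ \text{ on }U^\infty\qquad\text{and}\qquad u_f(x)=0\ \text{ whenever }xo\in U.
$$

In the rest of this section $\Gamma$ and $H$ are as in Theorem~\ref{thm:main}. We use the Cayley graph with edges $\{x,xs\}$, $s\in\supp\mu$.

\begin{lemma}\label{lem:barrier}
There is a partition $\Gamma=D_-\sqcup A\sqcup D_+$ into left $H$-invariant sets such that $H\backslash A$ is finite and no edge joins $D_-$ to $D_+$. Moreover, there are half-spaces $U_\pm$, with caps disjoint from $\Lambda_H$, such that $xo\in U_\pm$ implies $x\in D_\pm$.
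\end{lemma}

\begin{proof}
Deleting a suitable finite set of vertices from the quotient of the Cayley graph by $H$ leaves at least two infinite components. Let $A$ be the preimage of the deleted set, $D_-$ the preimage of one infinite component, and $D_+$ the rest of $\Gamma$. Each of $D_\pm$ contains infinitely many cosets $Hx$.

Since $\Gamma$ is cocompact, there is $C$ such that any $x,y\in\Gamma$ are joined by an edge path whose orbit points lie within distance $C$ of the segment $[xo,yo]$. Indeed, cut the segment into pieces of length at most one and approximate the cut points by orbit points. Consecutive group elements then differ by an element of a fixed finite set, and we fix a word for each element of that set.

Let $Q\subset\HH^n$ be a nonempty closed convex set on which $H$ acts cocompactly. Replacing $Q$ by a closed metric neighborhood, we may assume that it contains all points within distance $C$ of $Ao$. Only finitely many cosets $Hx$ have $xo\in Q$, so there are $x_\pm\in D_\pm$ with $x_\pm o\notin Q$. By convexity, $x_\pm o$ lies in a half-space $U_\pm$ disjoint from $Q$. Its cap misses $\Lambda_H$, because every point of $\Lambda_H$ is a limit of points of $Q$. If $xo\in U_\pm$, then $[x_\pm o,xo]$ misses $Q$. The above path from $x_\pm$ to $x$ therefore avoids $A$, and $x\in D_\pm$.
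\end{proof}

\begin{lemma}\label{lem:existence}
There is a bounded Borel function which is invisible from $U_-$ and nonzero on a nonempty open set.
\end{lemma}

\begin{proof}
Write $A=Hb_1\sqcup\cdots\sqcup Hb_N$. The image of $U_+^\infty$ in the Hausdorff space $H\backslash(\partial\HH^n\setminus\Lambda_H)$ is open and infinite. Hence $HU_+^\infty$ contains pairwise disjoint nonempty open $H$-invariant sets $E_0,\ldots,E_N$. Choose real numbers $c_0,\ldots,c_N$, not all zero, such that
$$
f=\sum_{i=0}^Nc_i\one_{E_i}\qquad\text{satisfies}\qquad u_f(b_1)=\cdots=u_f(b_N)=0.
$$
This is possible, as there are $N$ homogeneous linear equations and $N+1$ unknowns. Since $f$ is $H$-invariant, so is $u_f$, and therefore $u_f=0$ on $A$.

A sequence in $D_-o$ cannot converge to a point of $hU_+^\infty$ with $h\in H$, because $xo\in hU_+$ implies $x\in hD_+=D_+$. Thus $f$ vanishes at every accumulation point of $D_-o$, and in particular on $U_-^\infty$. If $xo\in U_-$, a walk from $x$ that never visits $A$ stays in $D_-$, and so has $f(Z_\infty)=0$. Both terms in \eqref{eq:stop} vanish, and $u_f(x)=0$.
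\end{proof}

\section{Density points and the Liouville integral transform}\label{sec:density}

The next lemma is a spherical form of \cite[Lemma~5.1]{Bog26}. It is an instance of unique continuation for Riesz potentials, which goes back to Riesz \cite{Riesz}; see also Ilmavirta--M\"onkk\"onen \cite{IM}.

\begin{lemma}\label{lem:injectivity}
Let $f$ be a bounded Borel function on $\partial\HH^n$ which vanishes on a nonempty open set $\Omega$. If
\begin{equation}\label{eq:transform}
\int\frac{f(w)}{|z-w|^{2d}}\,d\lambda(w)=0
\end{equation}
for all $z\in\Omega$, then $f=0$ $\lambda$-almost everywhere.
\end{lemma}

\begin{proof}
Put $t=z\cdot w$ and $q=1-t=\frac12|z-w|^2$. The spherical Laplacian in $z$ acts on functions of $t$ as $(1-t^2)\partial_t^2-d\,t\,\partial_t$, whence
$$
\Delta_zq^{-s}=s(2s+2-d)\,q^{-s-1}-s(s+1-d)\,q^{-s}.
$$
The first coefficient is nonzero for $s\geq d$. Differentiating under the integral, we find by induction that $\int fq^{-s}\,d\lambda=0$ for all $z\in\Omega$ and all integers $s\geq d$.

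For fixed $z\in\Omega$ and $w\notin\Omega$, the values of $q$ lie in an interval $[\varepsilon,2]$ with $\varepsilon>0$. By the Weierstrass theorem in the variable $1/q$, the powers $q^{-s}$, $s\geq d$, span a dense subspace of $C[\varepsilon,2]$. Hence
$$
\int f(w)\,(z\cdot w)^k\,d\lambda(w)=0\qquad(z\in\Omega,\ k\geq0).
$$
The left side is a homogeneous polynomial in $z\in\RR^n$. It vanishes on the open cone over $\Omega$, so its coefficients are zero. Thus $f\lambda$ annihilates every monomial in $w$, and $f\lambda=0$ by Stone--Weierstrass.
\end{proof}

A point $\zeta\in\partial\HH^n$ is {\em conical} if some sequence in $\Gamma o$ tends to $\zeta$ at bounded distance from the ray $[o,\zeta)$. For a cocompact lattice every point is conical. For an arbitrary lattice $\lambda$-almost every point is, by Poincar\'e recurrence.

\begin{lemma}\label{lem:uniqueness}
Let $\Gamma$ be a lattice, and suppose that $\nu$ is not singular with respect to $\lambda$. If a bounded Borel function $f$ is invisible from a half-space $U$, then $f=0$ $\lambda$-almost everywhere.
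\end{lemma}

\begin{proof}
Let $\phi$ be the density of the absolutely continuous part of $\nu$. The Lebesgue differentiation theorem \cite[Section~3.4]{Folland} states that, for $\lambda$-almost every $\zeta$ and for $c=\phi(\zeta)$, the total variation of $\nu-c\lambda$ on Euclidean balls satisfies
\begin{equation}\label{eq:density}
\lim_{r\to0}r^{-d}\,|\nu-c\lambda|\bigl(B(\zeta,r)\bigr)=0.
\end{equation}
Fix such a point $\zeta$ which is conical and has $c>0$.

Take $g_k\in\Gamma$ with $g_k^{-1}o\to\zeta$ at bounded distance from $[o,\zeta)$. Along a subsequence, $g_ko$ converges to some $z\in\partial\HH^n$. Replacing $g_k$ by $\gamma g_k$, for a fixed $\gamma\in\Gamma$, moves $g_k^{-1}o$ a bounded distance and replaces $z$ by $\gamma z$. The points $z$ so obtained are therefore dense. The integral in \eqref{eq:transform} is continuous on $U^\infty$, so by Lemma~\ref{lem:injectivity} it suffices to prove \eqref{eq:transform} when $z=\lim g_ko$ lies in $U^\infty$.

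Put $r_k=1-|g_ko|^2=1-|g_k^{-1}o|^2$. Conical convergence gives $|g_k^{-1}o-\zeta|=O(r_k)$. For $w\in\partial\HH^n$, the standard formulas for M\"obius maps of the ball \cite[Chapter~1]{Nic} read
$$
\frac{d(g_{k*}\lambda)}{d\lambda}(w)=\frac{r_k^d}{|g_ko-w|^{2d}},
\qquad
|g_k^{-1}w-g_k^{-1}o|=\frac{r_k}{|g_ko-w|}.
$$
On the compact set $K=\partial\HH^n\setminus U^\infty$ the denominators are bounded away from zero. Hence $g_k^{-1}K\subset B(\zeta,Cr_k)$ for some constant $C$. For large $k$ we have $g_ko\in U$, and so $\int_Kf\,d(g_{k*}\nu)=u_f(g_k)=0$. Consequently
$$
\begin{aligned}
c\,\biggl|\int_K\frac{f(w)}{|g_ko-w|^{2d}}\,d\lambda(w)\biggr|
&=r_k^{-d}\,\biggl|\int_Kf\,d\bigl(g_{k*}(\nu-c\lambda)\bigr)\biggr|\\
&\leq\sup|f|\cdot r_k^{-d}\,|\nu-c\lambda|\bigl(B(\zeta,Cr_k)\bigr).
\end{aligned}
$$
The last expression tends to zero by \eqref{eq:density}, while the integrand on the left converges uniformly on $K$. This proves \eqref{eq:transform}.
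\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:existence} gives a bounded Borel function which is invisible from a half-space and nonzero on a set of positive Lebesgue measure. By Lemma~\ref{lem:uniqueness}, $\nu$ is singular.
\end{proof}

\subsection*{Averaging over hyperplanes}
What follows is needed only for Theorem~\ref{thm:all}. Without $H$, we use a neighborhood of a hyperplane as the barrier. The linear system becomes infinite, but we can provide two unknowns for each equation and count them on average over all hyperplanes. The count is a measured version of the trace argument in \cite[Lemma~4.2]{Bog26}. It relies on the mass-transport principle, for which see Benjamini--Schramm \cite{BS01} and Aldous--Lyons \cite{AL07}. Sakamoto \cite{Sak26} uses this principle, in a different way, in his proof of singularity for Poisson--Voronoi tessellations.

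\begin{lemma}\label{lem:general}
For every lattice $\Gamma$ and every finitely supported admissible $\mu$, there is a bounded Borel function which is invisible from some half-space and nonzero on a nonempty open set.
\end{lemma}

\begin{proof}
Half-spaces $V$ correspond to unit spacelike vectors $(\sinh t,\theta\cosh t)$ in Minkowski space, where $\theta\in\partial\HH^n$ and $|t|$ is the distance from $o$ to the bounding hyperplane $\Pi_V$. They form an $n$-manifold with the isometry-invariant measure $d\sigma=(\cosh t)^{n-1}\,dt\,d\lambda(\theta)$. Let $L=\max_{s\in\supp\mu}\dist(o,so)$, and set
$$
A_V=\{a\in\Gamma:\dist(ao,\Pi_V)\leq L\},\qquad Y=\{V:e\in A_V\}.
$$
Then $A_{\gamma V}=\gamma A_V$ and $0<\sigma(Y)<\infty$. Suppose that numbers $F_V(a,b)\geq0$ are defined for $a,b\in A_V$, are Borel in $V$, and satisfy $F_{\gamma V}(\gamma a,\gamma b)=F_V(a,b)$ for $\gamma\in\Gamma$. Then
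\begin{equation}\label{eq:transport}
\int_Y\sum_{a\in A_V}F_V(a,e)\,d\sigma(V)=\int_Y\sum_{b\in A_V}F_V(e,b)\,d\sigma(V).
\end{equation}
To see this, extend $F_V$ by zero to $\Gamma\times\Gamma$, integrate $F_V(a,e)=F_{a^{-1}V}(e,a^{-1})$ over all $V$, and sum over $a\in\Gamma$.

\smallskip
{\em The unknowns.} For $b\in A_V$ let $p_b$ be the orthogonal projection of $bo$ to $\Pi_V$. The family $(p_b)$ is locally finite. Its members are distinct unless $\Pi_V$ is perpendicular to a geodesic through two points of $\Gamma o$. Such $V$ lie on countably many curves, and we discard this $\Gamma$-invariant null set. Let $\rho_b>0$ be the minimum of $1$ and the distance from $p_b$ to the other points $p_a$. For $i=1,2$, let $E_V(b,i)\subset V^\infty$ consist of the endpoints of the rays into $V$ perpendicular to $\Pi_V$ at the points $y$ with
$$
(i-1)\rho_b/4<\dist(y,p_b)<i\rho_b/4.
$$
These sets are nonempty, open and pairwise disjoint. They depend on $V$ in a Borel way, and $E_{\gamma V}(\gamma b,i)=\gamma E_V(b,i)$.

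\smallskip
{\em The equations.} For $a,b\in A_V$ put
$$
m_V(a;b,i)=(a_*\nu)\bigl(E_V(b,i)\bigr),\qquad
M_V(b)=\sum_{a\in A_V}\sum_{i=1}^2m_V(a;b,i).
$$
Disjointness gives $\sum_{b,i}m_V(a;b,i)\leq1$, so $\int_YM_V(e)\,d\sigma\leq\sigma(Y)$ by \eqref{eq:transport}. After discarding another invariant null set, all the numbers $M_V(b)=M_{b^{-1}V}(e)$ are finite. The nonnegative matrix $m_V(a;b,i)/(1+M_V(b))$ has row and column sums at most one. By Cauchy--Schwarz, it defines an operator of norm at most one between real Hilbert spaces,
$$
T_V:\ell^2(A_V\times\{1,2\})\longrightarrow\ell^2(A_V).
$$

\smallskip
{\em A nonzero solution.} Let $W_V$ be the partial isometry in the polar decomposition of $T_V$. It is the strong limit of $T_V(T_V^*T_V+1/k)^{-1/2}$ as $k\to\infty$. Approximating $(x+1/k)^{-1/2}$ by polynomials on $[0,1]$, we see that the matrix entries of $W_V$ are Borel in $V$ and $\Gamma$-equivariant. Thus \eqref{eq:transport} applies to $F_V(a,b)=\sum_iW_V(a;b,i)^2$, and gives
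$$
\int_Y\bigl(\|W_V\delta_{(e,1)}\|^2+\|W_V\delta_{(e,2)}\|^2\bigr)\,d\sigma
=\int_Y\|W_V^*\delta_e\|^2\,d\sigma\leq\sigma(Y).
$$
If every $T_V$ were injective, every $W_V$ would be an isometry and the left side would equal $2\sigma(Y)$. Hence, for some $V$, there is a nonzero vector $c\in\ker T_V$. Put
$$
f=\sum_{b\in A_V}\sum_{i=1}^2\frac{c(b,i)}{1+M_V(b)}\,\one_{E_V(b,i)}.
$$
This function is bounded, is nonzero on a nonempty open set, and vanishes outside $V^\infty$. Moreover, $u_f(a)=(T_Vc)(a)=0$ for all $a\in A_V$.

Let $U$ be the half-space opposite to $V$, so that $f=0$ on $U^\infty$, and let $xo\in U$. The steps of the walk have length at most $L$. If a walk from $x$ avoids $A_V$, its orbit points therefore stay in $U$, and $Z_\infty\notin V^\infty$. Now \eqref{eq:stop} gives $u_f(x)=0$, so $f$ is invisible from $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Combine Lemmas~\ref{lem:general} and~\ref{lem:uniqueness}.
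\end{proof}

\end{document}
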